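\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tin}{t_{\mathrm{in}}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Solitons from small data for the critical and short-range Schr\"odinger equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
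\maketitle

\begin{abstract}
We study $i\partial_tu+\frac12\Delta u=\lambda|u|^\alpha u$ in dimensions $n\ge19$, for the critical power $\alpha=2/n$ and for short-range powers up to $\min\{2/19,4/(n+10)\}$. For every $\lambda\ne0$ with $\operatorname{Im}\lambda\le0$, each radial $L^2$ solution, however large, is a scaling limit of solutions whose data tend to zero in the Schwartz class. In the focusing case, every Schwartz neighbourhood of zero contains $C_0^\infty$ data whose solution develops a ground state soliton and keeps it for all time. Hence the modified scattering theorem of Hayashi and Naumkin does not extend to all dimensions, and the conjecture that small data scatter whenever $\alpha>2/n$ is false.
\end{abstract}

\section{Introduction}\label{s1}

This paper concerns small, smooth and localized solutions of
\begin{equation}\label{NLS}
i\partial_tu+\tfrac12\Delta u=\lambda|u|^\alpha u,\qquad u(0,x)=u_0(x),\qquad x\in\R^n,
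\end{equation}
where $\lambda\ne0$, $\operatorname{Im}\lambda\le0$ and $2/n\le\alpha<4/n$. A free wave of size $\varepsilon$ obeys
\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}\le C\varepsilon t^{-n/2},
\end{equation}
and so creates a potential $|u|^\alpha$ of order $t^{-n\alpha/2}$. This is integrable at infinity in the short-range case $\alpha>2/n$, and just fails to be so in the critical case $\alpha=2/n$. One therefore expects small solutions to satisfy (\ref{decay}) and to scatter, with a logarithmic correction when $\alpha=2/n$. We show that this expectation is wrong in high dimensions.

For $\alpha=2/n$, $\lambda\in\R$ and $n\le3$, Hayashi--Naumkin \cite{HN} proved (\ref{decay}) and the formula
\[
u(t,x)=t^{-n/2}e^{i\frac{|x|^2}{2t}-i\lambda|W(x/t)|^{2/n}\log t}\,W(x/t)+o_{L^2}(1)
\]
for small data in weighted Sobolev spaces. They reduce the equation to an ODE for the profile, with a remainder controlled by a weighted norm of order greater than $n/2$. Other proofs for $n=1$ are due to Lindblad--Soffer \cite{LS}, Kato--Pusateri \cite{KP} and Ifrim--Tataru \cite{IT}. Shimomura \cite{Sh} treated the dissipative case. Liu--Zhang \cite{LZ}, whose paper is our starting point, formulate the critical equation on $\R^n$ with a general dispersion relation. For a class of elliptic symbols they obtain decay and asymptotics when $n=2$, by semiclassical analysis. The recent construction of large-data modified wave operators by Shen--Wu \cite{SW} is also for $n\le3$.

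When $n\ge4$, the nonlinearity is not smooth enough at $u=0$ for these methods. Hayashi--Li--Naumkin \cite{HLN} and Cazenave--Naumkin \cite{CN2} obtained sharp decay in such dimensions for special data satisfying a nonvanishing condition. The case of general small data remained open.

There is a similar gap for short-range powers. Small data scatter for all $2/n<\alpha<4/n$ if $n\le3$, and for $4/(n+2)<\alpha<4/n$ if $n\ge4$; see Cazenave--Weissler \cite{CW} and the refinements in \cite{GOV,NO,BFGV}. The conjecture that suitably small data scatter for every $\alpha>2/n$ in every dimension is recorded in the introduction of \cite{CN1}. In the focusing case, rescaled standing waves are small in $L^2(\langle x\rangle^{2s}dx)$ for $s<2/\alpha-n/2$. They are large for every stronger weight, so they say nothing about this conjecture.

To state the results we need some notation. We write $\|\cdot\|_r$ for the norm of $L^r(\R^n)$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $A\lesssim B$ for $A\le CB$. We set $\Sigma=H^1\cap L^2(|x|^2dx)$. The norms $\|g\|_{k,k}=\sum_{j\le k}\|\langle x\rangle^k\nabla^jg\|_2$ define the topology of the Schwartz class $\mathcal S$. Equation (\ref{NLS}) is invariant under
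\[
u^T(t,x)=T^{2/\alpha}u(T^2t,Tx).
\]
Throughout the paper we assume
\begin{equation}\label{range}
n\ge19,\qquad \frac2n\le\alpha\le\min\Big\{\frac2{19},\frac4{n+10}\Big\}.
\end{equation}

The first theorem says that the small data problem contains the whole radial large data problem.

\begin{thm}\label{T1}
Assume (\ref{range}), $\lambda\ne0$ and $\operatorname{Im}\lambda\le0$. Let $\Psi$ be the solution of (\ref{NLS}) with an arbitrary radial datum in $L^2$. There are $T_j\to\infty$ and radial $u_{0,j}\in C_0^\infty(\R^n)$, with $u_{0,j}\to0$ in $\mathcal S$, whose solutions $u_j$ satisfy
\begin{equation}\label{univ}
\lim_{j\to\infty}\ \sup_{1/M\le t\le M}\|u_j^{T_j}(t)-\Psi(t)\|_{L^2(|x|\le M)}=0\qquad\text{for every }M>1.
\end{equation}
In particular, there are such data and times $t_j\to\infty$ with $t_j^{1/\alpha}\|u_j(t_j)\|_\infty\to\infty$. Since $1/\alpha\le n/2$, no bound $\|u(t)\|_\infty\le Ct^{-n/2}$ holds uniformly on a neighbourhood of zero in $\mathcal S$.
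\end{thm}

In the focusing case we can follow the solution for all time. Let $R$ be the positive radial $H^1$ solution of $-\frac12\Delta R+R=R^{1+\alpha}$.

\begin{thm}\label{T2}
Assume (\ref{range}) and $\lambda=-1$. There are $T_j\to\infty$ and radial $u_{0,j}\in C_0^\infty(\R^n)$, with $u_{0,j}\to0$ in $\mathcal S$, such that
\begin{equation}\label{soliton}
\lim_{j\to\infty}\ \sup_{t\ge1}\ \inf_{\vartheta\in\R}\|u_j^{T_j}(t)-e^{i\vartheta}R\|_{H^1(|x|<t)}=0.
\end{equation}
In particular, for each large $j$,
\[
\liminf_{t\to\infty}\int_{|x|\le T_j}|u_j(t,x)|^2dx>0.
\]
Thus $u_j$ does not scatter. Nor is it of the form $t^{-n/2}e^{i\Phi(t,x)}W(x/t)+o_{L^2}(1)$ for any $W\in L^2$ and any real phase $\Phi$.
\end{thm}

\begin{rem}
For $n\ge28$, small data scattering for the focusing equation fails when $2/n\le\alpha\le4/(n+10)$, and by \cite{CW} it holds when $4/(n+2)<\alpha<4/n$. The threshold is therefore $4/n+O(n^{-2})$ and not $2/n$, whatever Schwartz seminorms are used to measure smallness.
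\end{rem}

\begin{rem}
We do not claim that $19$ is optimal, and we prove nothing for $4\le n\le18$. For $\alpha=2/n$, the amplitude $\varepsilon$ in (\ref{par}) below tends to zero as soon as $n\ge9$. The restriction $n\ge19$ comes from the error estimate (\ref{err}).
\end{rem}

Let us outline the proof. We construct a wave $\varepsilon t^{-n/2}e^{i|x|^2/2t}V(1/t,x/t)$ whose amplitude $V$ vanishes only at one late time $t=T$, on finitely many spheres $|x|=r_jT$. There the nonlinearity is singular, so each sphere radiates at all frequencies. In particular it radiates at frequency zero, with a strength that we compute and that is not zero. At the spatial scale $T$, the radiation looks like the free evolution of a measure on $|x|=r_j$, of total mass comparable to
\[
\big(\varepsilon T^{2/\alpha-n/2-2}\big)^{1+\alpha}T^{-3}.
\]
Under (\ref{range}) this can be of order one while $\varepsilon\to0$. By choosing the spheres and the curvature of $V$ on them, we make the sum of these measures approximate any given radial function. The high frequencies of the radiation carry far more mass than the part that we keep, and the main task is to show that they leave without effect. To reach infinite time we then use an almost monotone localized energy.

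Several tools come from earlier work. Polynomial lower bounds for the amplitude are used as in \cite{CN1,CN2}. That zeros of a solution limit its regularity was shown by Cazenave--Dickstein--Weissler \cite{CDW}. Our time-weighted norms are in the spirit of \cite{CW2}. The localized energy combines the pseudo-conformal law with monotonicity arguments of the type found in Graf \cite{Gr} and Martel--Merle--Tsai \cite{MMT}. The last step is the variational argument of Cazenave--Lions \cite{CL}.

Section \ref{s2} collects estimates for the Schr\"odinger flow. Theorem \ref{T1} is proved in Section \ref{s3} and Theorem \ref{T2} in Section \ref{s4}. The Appendix contains the proof of Lemma \ref{lI}.

\section{Estimates for the Schr\"odinger flow}\label{s2}

Set
\[
f(u)=|u|^\alpha u,\qquad p=1+\alpha,\qquad \beta=\frac{n\alpha}2,\qquad \nu=2\alpha+\frac{3\alpha}{p}.
\]
Assumption (\ref{range}) gives
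\begin{equation}\label{num}
1\le\beta\le2-5\alpha,\qquad \nu+\beta<2,\qquad \nu\le\tfrac{198}{399}<\tfrac12 .
\end{equation}
Let $\cL=i\partial_t+\frac12\Delta$, $S(t)=e^{it\Delta/2}$ and $J=x+it\nabla$. Then $[J,\cL]=0$. We write $\|g(t)\|_{\cH}=\|g(t)\|_2+\|Jg(t)\|_2$. The change of variables
\[
\wt g(t,y)=t^{n/2}e^{-it|y|^2/2}g(t,ty)
\]
turns $J$ into $i\nabla$, $\cL$ into $i\partial_t+\frac1{2t^2}\Delta$, and $f(g)$ into $t^{-\beta}f(\wt g)$. Also $\|g\|_r=t^{-n(1/2-1/r)}\|\wt g\|_r$. We fix an even $\chi\in C_0^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

We use the dispersive and Strichartz estimates and their standard consequences \cite{Caz,KT}. Equation (\ref{NLS}) is globally well posed in $L^2$ for positive times. For data in $\Sigma$ the solution is continuous in $\Sigma$, and $u$, $Ju$ lie locally in time in all Strichartz spaces. On a compact time interval, a solution is stable in $L^\infty L^2$ under $L^2$ perturbations of the datum and $L^1L^2$ perturbations of the equation.

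The real differential of $f$ satisfies $|f'(a+b)-f'(a)|\lesssim\min\{|b|^\alpha,|a|^{\alpha-1}|b|\}$. Hence, with $\Lambda(a,b)=f(a+b)-f(a)-f(b)$,
\begin{gather}
\begin{gathered}
|f(a)-f(b)|\lesssim(|a|^\alpha+|b|^\alpha)|a-b|,\\
|\nabla(f(a)-f(b))|\lesssim|a|^\alpha|\nabla(a-b)|+|a-b|^\alpha|\nabla b|,
\end{gathered}\label{f1}\\
|\Lambda(a,b)|\lesssim|a|^\alpha|b|,\qquad
|\nabla\Lambda(a,b)|\lesssim|a|^\alpha|\nabla b|+|a|^{\alpha-1}|\nabla a||b|.\label{f2}
\end{gather}
By gauge invariance these bounds also hold with $J$ in place of $\nabla$.

For $m>n$, let $\cM$ be the space of smooth functions for which all the seminorms $\|\jy^m\nabla^kg\|_\infty$ are finite.

\begin{lem}\label{lloc}
(a) Let $g$ be supported in a set $E$ of diameter at most $\rho$. If $\operatorname{dist}(y,E)\ge\delta>0$, then for every integer $j\ge0$
\[
|S(t)g(y)|\le C_{j,\rho,\delta}|t|^{j-n/2}\operatorname{dist}(y,E)^{-j}\|g\|_{H^j}.
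\]
(b) The operators $S(t)$ are bounded on $\cM$, uniformly for $|t|\le1$.
\end{lem}
\begin{proof}
For (a), integrate by parts $j$ times in $(2\pi it)^{-n/2}\int e^{i|y-y'|^2/2t}g(y')dy'$. For (b), split $\nabla^kg$ by a partition of unity at unit scale. Treat the pieces near $y$ by Sobolev embedding and the conservation of Sobolev norms. Treat the others by (a) with $j>m+n$.
\end{proof}

Define $\kappa$, $q$ and $\gamma$ by
\[
\kappa=1-2\alpha=n\Big(\frac12-\frac1q\Big),\qquad \gamma=\kappa-\frac12+\frac\alpha4 .
\]
Then $\frac12<\kappa<1$ and $0<\gamma<\frac12$. By (\ref{num}) we have $\beta/(2+\alpha)\le\kappa\le\beta/p$. Therefore
\begin{equation}\label{q}
q>\frac{2n}{n-1},\qquad 2+\alpha\le q\le2p .
\end{equation}

\begin{lem}\label{lsph}
Let $g$ be a measure of total variation $\|g\|_1$, supported in a fixed annulus $\rho^{-1}\le|x|\le\rho$. Suppose that $g$ is radial, or is $x/|x|$ times a radial measure. Then for $t>0$
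\[
|S(t)g(x)|\lesssim t^{-n/2}\langle x/t\rangle^{-(n-1)/2}\|g\|_1,\qquad \|S(t)g\|_q\lesssim t^{-\kappa}\|g\|_1 .
\]
\end{lem}
\begin{proof}
Write the kernel formula in polar coordinates. The Fourier transform of a smooth density on $\mathbb S^{n-1}$ is $O(\langle\xi\rangle^{-(n-1)/2})$, which gives the first bound. The second follows from (\ref{q}).
\end{proof}

The next norms are adapted to such spherical waves. Let $I=[t_-,t_+]\subset(0,t_0]$ with $t_0\le1$. Put $\tau=t-t_-$ and
\[
\cD g(t)=-i\int_{t_-}^tS(t-t')g(t')dt'.
\]
With $\gamma'=p\gamma+\frac\alpha2=\frac12-\frac{3\alpha}4-\frac{7\alpha^2}4$, define
\begin{gather*}
\|g\|_Y=\|\tau^\gamma g\|_{L^2(I;L^q)},\qquad \|g\|_{Y^1}=\|g\|_Y+\|Jg\|_Y,\\
\|g\|_{\mathcal B}=\|g\|_{L^{q'}(|x|<2)}+\|g\|_{L^2(|x|>1)},\qquad \|g\|_{Y'}=\|\tau^{\gamma'}g\|_{L^{2/p}(I;\mathcal B)} .
\end{gather*}
The pair $(2/\kappa,q)$ is admissible, so the Strichartz norms control the $Y$ norm.

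\begin{lem}\label{lY}
(a) If $a$ is radial, then $\||a|^\alpha b\|_{Y'}\lesssim(\|a\|_Y\|a\|_{Y^1})^{\alpha/2}\|b\|_Y$.\\
(b) $\|g\|_{L^1(I;\mathcal B)}+\|\cD g\|_Y\lesssim t_0^{\alpha/4}\|g\|_{Y'}$.\\
(c) Suppose that $g$ has finite Strichartz norms on $I$, that $|\cL g|\lesssim|a|^\alpha|g|+|G|$, and that $\|a\|_Y\le M$. If $t_0$ is small in terms of $M$, then $\|g\|_{L^\infty L^2}\lesssim\|g(t_-)\|_2+\|G\|_{L^1L^2}$.
\end{lem}
\begin{proof}
(a) By (\ref{q}) we have $q/p\ge q'$, and the exponent $r$ defined by $\alpha/r=1/2-1/q$ satisfies $r\ge q$. H\"older's inequality gives
\[
\||a|^\alpha b\|_{\mathcal B}\lesssim\big(\|a\|_q+\|a\|_{L^\infty(|x|>1)}\big)^\alpha\|b\|_q .
\]
Since $|\nabla|a||\le t^{-1}|Ja|$, integration along a ray gives $\|a\|^q_{L^\infty(|x|>1)}\lesssim t^{-1}\|a\|_q^{q-1}\|Ja\|_q$. As $q\ge2$ and $\tau\le t\le1$, the sum in parentheses is at most $C\tau^{-1/2}\|a\|_q^{1/2}(\|a\|_q+\|Ja\|_q)^{1/2}$. Now apply H\"older's inequality in time.

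(b) The $L^1$ bound follows from $\|\tau^{-\gamma'}\|_{L^{2/(1-\alpha)}(I)}\lesssim t_0^{\alpha/4}$. The part of $g$ in $|x|>1$ is then handled by the Strichartz estimate. For the other part, the dispersive estimate leaves us with
\[
\tau^\gamma\int_0^\tau(\tau-\tau')^{-\kappa}\|g(t_-+\tau')\|_{\mathcal B}\,d\tau' .
\]
The range $\tau'<\tau/2$ contributes at most $C\tau^{\gamma-\kappa}\|g\|_{L^1\mathcal B}$, and $\tau^{\gamma-\kappa}\in L^2(0,1)$. For $\tau'>\tau/2$ we have
\[
\tau^\gamma(\tau')^{-\gamma'}(\tau-\tau')^{-\kappa}\lesssim(\tau-\tau')^{\gamma-\gamma'-\kappa}\le(\tau-\tau')^{\alpha-1}.
\]
This kernel has norm $O(t_0^{\alpha/2})$ in $L^{2/(2-\alpha)}(0,t_0)$. By Young's inequality it maps $L^{2/p}$ to $L^2$.

(c) Let $(b,r)$ be the admissible pair with $2/b=\beta/q<1$. Then
\[
\||a|^\alpha g\|_{L^{b'}L^{r'}}\le t_0^{1-\beta/q-\alpha}\|a\|_{L^1L^q}^\alpha\|g\|_{L^bL^r}.
\]
The power of $t_0$ is positive by (\ref{num}), and $\|a\|_{L^1L^q}\lesssim M$ because $\gamma<1/2$. So this term can be absorbed in the Strichartz estimate.
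\end{proof}

The last lemma gives the strength of the radiation at frequency zero. It is proved in the Appendix.

\begin{lem}\label{lI}
For every $r>0$ the limit
\[
\mathcal I(r)=\lim_{\rho\to\infty}\iint_{\R^2}e^{i(rX+r^2\xi/2)}\chi(X/\rho)\chi(\xi/\rho^2)f(X^2+i\xi)\,dXd\xi
\]
exists and is positive.
\end{lem}

\section{Proof of Theorem \ref{T1}}\label{s3}

Both theorems rest on the following proposition, in which $u$ is the rescaled solution.

\begin{prop}\label{P}
Let $Q\in C_0^\infty(\R^n\setminus\{0\})$ be radial and nonzero, and let $\Psi$ be the solution with $\Psi(0)=Q$. There is $t_Q\in(0,1]$ with the following property. Let $t_0\in(0,t_Q]$, $k_0\ge1$, $K\ge1$ and $\delta\in(0,1)$. For some arbitrarily large $T$ there are $\tin\in(0,\delta t_0)$, a radial solution $u$ of $\cL u=\lambda f(u)$ on $[\tin,\infty)$, and a radial $z\in C([t_0,T^{40}];H^1)$ such that:

(a) $u_0(x)=T^{-2/\alpha}u(\tin,x/T)$ belongs to $C_0^\infty$, and $\|u_0\|_{k_0,k_0}\le\delta$.

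(b) $z=\wt u$ for $|y|\le K$, $\|z(t)-\wt u(t)\|_{H^1}\le T^5$, and $\|z(t_0)-\wt\Psi(t_0)\|_{H^1}\le\delta$.

(c) $i\partial_tz+\frac1{2t^2}\Delta z=\lambda t^{-\beta}f(z)+G$, where $G=0$ for $|y|\le K$ and
\[
\|G\|_2\le\frac\delta t\big(1+\|z\|_2\big),\qquad
\|\nabla G\|_2\le\frac\delta t\big(1+\|z\|_2+\|\nabla z\|_{L^2(|y|>K)}\big).
\]
\end{prop}

Note that if $v$ is the solution of (\ref{NLS}) with datum $u_0$, then $v^T(t)=u(t+\tin)$.

We first fix the parameters. By (\ref{q}) we can choose $\sigma\in(0,\alpha/8)$ such that $\jy^{-(n-1)/2+(n+7)\sigma/2}\in L^q$. Put
\[
c_0=\tfrac12\min\{2-\beta-\nu,\tfrac14\},\qquad c=\tfrac1{10}\min\{c_0,\sigma,\tfrac12-\nu\},\qquad m=2k_0+n+1 .
\]
Let $N$ be a large integer, and set
\[
r_j=\frac jN,\qquad a_j=\int_{r_{j-1}<|x|\le r_j}Q\,dx .
\]
We keep only the indices with $a_j\ne0$. The corresponding spheres lie in an annulus depending only on $Q$. By Lemma \ref{lI} there are $b_j\in\mathbb C\setminus\{0\}$ with
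\begin{equation}\label{bj}
-i\lambda|\mathbb S^{n-1}|\,r_j^{n-1}\,\mathcal I(r_j)f(b_j)=a_j .
\end{equation}
For fixed $N$ we let $T\to\infty$ through multiples of $4\pi N^2$, so that $e^{iTr_j^2/2}=1$. The symbol $o(1)$ refers to this limit. Finally, put
\begin{equation}\label{par}
\mu=T^{2+3/p-n/2},\quad \varepsilon=\mu T^{n-2/\alpha},\quad s_*=T^{-1},\quad \ell=T^{c-1},\quad \theta=T^{-c_0}.
\end{equation}
Then $\mu^\alpha=T^{\nu-\beta}$ and $\varepsilon^\alpha=T^{\nu+\beta-2}\to0$.

\subsection{An approximate solution with prescribed zeros}

In this subsection constants may depend on everything except $T$, and each estimate is asserted for $T$ large enough.

Let $\varrho(y)=\min\{1,\min_j||y|-r_j|\}$. Fix $\varrho_0>0$ so small that $\Omega=\{\varrho\le2\varrho_0\}$ is a disjoint union of annuli, one around each sphere, and $0\notin\Omega$. For radial functions,
\begin{equation}\label{rad}
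\|g\|_{C^k(\Omega)}\lesssim\|g\|_{H^{k+1}}.
\end{equation}
Choose a smooth radial complex function $W$ with no zeros off the spheres, such that $W=b_j(|y|-r_j)^2$ on the $j$-th annulus and $W=\jy^{-m}$ for large $|y|$. Put
\[
V_0(s)=S(s_*-s)W,\qquad d(s,y)=\big(\varrho(y)^2+|s-s_*|\big)^{1/2}.
\]
By Lemma \ref{lloc}(b), $V_0$ and its $s$-derivatives are bounded in $\cM$. Taylor's formula gives $V_0=W+O(|s-s_*|\jy^{-m})$ and, on the $j$-th annulus,
\begin{equation}\label{model}
V_0=b_j\big((|y|-r_j)^2-i(s-s_*)\big)+O(d^3).
\end{equation}
Use (\ref{model}) where $d$ is small, and the preceding formula elsewhere. This gives a small $s_0>0$, independent of $T$, such that $|V_0|\sim d^2\jy^{-m}$ for $0\le s\le s_0$.

From now on $s\in[T^{-42},s_0]$. We look for an approximate solution $V=V_0+Z$ of
\begin{equation}\label{Veq}
-i\partial_sV+\tfrac12\Delta V=\lambda\varepsilon^\alpha s^{\beta-2}\cG(Z),\qquad \cG(Z)=(1-\Theta)f(V_0+Z),
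\end{equation}
where
\[
\Theta=\sum_j\Theta_j,\qquad \Theta_j=\chi\Big(\frac{|y|-r_j}{\ell}\Big)\chi\Big(\frac{s-s_*}{\ell^2}\Big).
\]
Thus the nonlinearity is switched off near the zeros. Put
\[
d_0(s)=(|s-s_*|+\ell^2)^{1/2},\qquad \ell_s=(s+s_*)^{1-c}.
\]
Then $\ell_s\lesssim d_0(s)$, and $d\sim\varrho+d_0$ on the support of $1-\Theta$. By (\ref{num}),
\begin{equation}\label{small}
\varepsilon^\alpha\int_{T^{-42}}^{s_0}s^{\beta-2}|s-s_*|^{-1/4}ds\lesssim\big(T^{\nu+\beta-2}+T^{\nu-3/4}\big)\log T\lesssim\theta .
\end{equation}

Given a radial source $g$, set
\begin{gather*}
H(s)=i\lambda\varepsilon^\alpha\int_{s_0}^sS(s'-s)g(s')(s')^{\beta-2}ds',\\
\cT g(s)=H(s)-S(s_*-s)\sum_j\chi\Big(\frac{|y|-r_j}{\varrho_0}\Big)\Big(H(s_*,r_j)+(|y|-r_j)\partial_rH(s_*,r_j)\Big).
\end{gather*}
Then $(-i\partial_s+\frac12\Delta)\cT g=\lambda\varepsilon^\alpha s^{\beta-2}g$. Moreover, $\cT g(s_*)$ and its gradient vanish on the spheres.

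\begin{defn}
A family $Z=Z_T(s,y)$ of radial functions is \emph{controlled} if, for all $k\ge0$ and $\eta>0$,
\begin{align}
|\nabla^kZ|&\le C_{k,\eta}\,\theta\jy^{-m}\quad\text{on }\{\varrho\ge\eta\},\label{Z1}\\
\|Z(s)\|_{H^{3+k}}&\le C_k\,\theta\,\ell_s^{-k},\label{Z2}\\
|Z|&\le C\theta d^2\quad\text{on }\Omega.\label{Z3}
\end{align}
\end{defn}

We also use the norms
\[
\|Z\|_*=\sup_s\Big(\|Z\|_{H^3}+\sup_\Omega\frac{|Z|}{d^2}\Big),\qquad
\|g\|_{**}=\sup_s\Big(d_0^{1/2}\|g\|_{H^3}+\sup_\Omega\frac{|g|}{d^2}\Big).
\]

\begin{lem}\label{lit}
We have $\|\cT g\|_*\lesssim\theta\|g\|_{**}$. If $Z$ and $Z'$ are controlled, then $\cT\cG(Z)$ is controlled and $\|\cG(Z)-\cG(Z')\|_{**}\lesssim\|Z-Z'\|_*$.
\end{lem}
\begin{proof}
\emph{Step 1: the bound for $\cT$.} Let $\|g\|_{**}\le1$. By (\ref{small}), $\|H(s)\|_{H^3}\lesssim\theta$. By (\ref{rad}) and Lemma \ref{lloc}(b), $\cT g-H$ is $O(\theta)$ in $\cM$. Hence $\cT g$ is $O(\theta)$ in $H^3$ and in $C^2(\Omega)$. On $\Omega$ we get $|\cT g(s_*)|\lesssim\theta\varrho^2$, and the equation gives
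\[
|\partial_s\cT g|\lesssim\theta+\varepsilon^\alpha s^{\beta-2}d^2 .
\]
Integrate from $s_*$ to $s$, using that $d$ increases with $|s-s_*|$. This yields $|\cT g|\lesssim\theta d^2$.

\emph{Step 2: the nonlinearity.} Let $Z$ be controlled and $V=V_0+Z$. Then
\begin{equation}\label{Vb}
|V|\sim d^2\jy^{-m},\qquad |\nabla V|\lesssim d\jy^{-m},\qquad |\nabla^2V|\lesssim\jy^{-m}.
\end{equation}
Near the spheres, the middle bound follows from the other two by interpolation on a radial interval of length comparable to $d$. By (\ref{Z1}) and (\ref{Vb}), all derivatives of $\cG(Z)$ are $O(\jy^{-m})$ on each set $\{\varrho\ge\eta\}$. We claim that
\begin{equation}\label{Gb}
\|\cG(Z)(s)\|_{H^{3+k}}\lesssim d_0^{-1/2}\ell_s^{-k}.
\end{equation}
Only the region $\varrho\le\varrho_0$ needs attention. There $|f^{(l)}(V)|\lesssim d^{2-2l}$ and $|\nabla^l\Theta|\lesssim d^{-l}$. So a derivative of order $3+k$ is bounded by a sum of terms
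\[
d^{\,2-l_0}\prod_{i\ge1}\frac{|\nabla^{l_i}V|}{d^2},\qquad l_0+l_1+\dots=3+k,
\]
restricted to the support of $1-\Theta$. Each quotient is $O(d^{-l_i})$ if $l_i\le2$. If $l_i\ge3$ it is $O(d^{-2}\ell_s^{2-l_i})=O(\ell_s^{-l_i})$, by (\ref{rad}) and (\ref{Z2}).

If $l_i\le2$ for all $i\ge1$, the term is $O(d^{-1-k})$, and its $L^2$ norm is $O(d_0^{-1/2-k})$. If, say, $l_1\ge3$, its $L^2$ norm is at most
\[
C\|\nabla^{l_1}V\|_2\,\ell_s^{-(3+k-l_1)}\lesssim\ell_s^{-k}.
\]
This proves (\ref{Gb}). In particular $\|\cG(Z)\|_{**}\lesssim1$.

For the difference, write
\[
\cG(Z)-\cG(Z')=(1-\Theta)\int_0^1f'\big(V_0+aZ+(1-a)Z'\big)(Z-Z')\,da .
\]
On $\{\varrho\le\varrho_0\}$ we have $|\nabla^l(Z-Z')|\lesssim d^{2-l}\|Z-Z'\|_*$ for $l\le2$, by the same interpolation. The computation above with $k=0$ therefore applies, with one factor $V$ replaced by $Z-Z'$. On $\{\varrho\ge\varrho_0\}$ the multiplier $f'(\cdots)$ has bounded derivatives. This proves the Lipschitz bound.

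\emph{Step 3: $\cT\cG(Z)$ is controlled.} Step 1 gives (\ref{Z3}) and shows that the correction term satisfies (\ref{Z1}) and (\ref{Z2}). For $H$, estimate (\ref{Z2}) follows from (\ref{Gb}) and (\ref{small}), because $\ell_{s'}\ge\ell_s$ when $s'\ge s$.

To prove (\ref{Z1}) for $H$, split $\cG(Z)$ smoothly into a part supported in $\{\varrho\ge\eta/4\}$ and a part supported in $\{\varrho\le\eta/2\}$. The first part is bounded in $\cM$, so Lemma \ref{lloc}(b) applies. For the second, use Lemma \ref{lloc}(a) with $j\ge m$, together with (\ref{Gb}) and $|s'-s|\le s'$. On $\{\varrho\ge\eta\}$, the $k$-th derivatives of its evolution under $S(s'-s)$ are bounded by
\[
C(s')^{j-n/2}\ell_{s'}^{-j-k}\jy^{-m}\lesssim(s'+s_*)^{cj-n/2-k}\jy^{-m}.
\]
This is $O(\jy^{-m})$ for large $j$. Integration with (\ref{small}) finishes the proof.
\end{proof}

Let $Z_0=0$ and $Z_{l+1}=\cT\cG(Z_l)$. By Lemma \ref{lit}, each $Z_l$ is controlled and
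\[
\|\cG(Z_l)-\cG(Z_{l-1})\|_{**}\le C_l\theta^l.
\]
Fix $l$ with $c_0l>n+6$ and put $V=V_0+Z_l$. Set $\tin=1/(s_0T^2)$, and define $U$ on $[\tin,T^{40}]$ by
\[
\wt U(t,y)=\mu V\Big(\frac1{T^2t},\frac yT\Big).
\]
Since $\varepsilon^\alpha T^{2-2\beta}=\mu^\alpha$, a direct computation gives
\begin{equation}\label{Ueq}
\cL U=\lambda f(U)-F+\cR,\qquad \|\cR(t)\|_{\cH}\le T^{-5}t^{-\beta},
\end{equation}
where
\[
F=\sum_jF_j,\qquad F_j=\lambda\,\Theta_j\Big(\frac1{T^2t},\frac x{Tt}\Big)f(U).
\]

Because $H(s_0)=0$, the function $V(s_0)$ is bounded in $\cM$. Hence
\[
T^{-2/\alpha}U(\tin,x/T)=\varepsilon s_0^{n/2}e^{is_0|x|^2/2}V(s_0,s_0x)
\]
is $O(\varepsilon)$ in the norm $\|\cdot\|_{k_0,k_0}$. Approximate it in this norm by a radial $u_0\in C_0^\infty$, and let $u$ be the solution with $u(\tin,x)=T^{2/\alpha}u_0(Tx)$. If the approximation is close enough, then Proposition \ref{P}(a) holds and
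\begin{equation}\label{init}
\|u(\tin)-U(\tin)\|_{\cH}\le T^{-3}.
\end{equation}

\subsection{The radiation from the zeros}

From now on, constants that may depend on $N$ or $k_0$ are written $C_N$. Implicit constants may depend on $Q$.

Put $t_-=T^{-1}-3\ell^2$. The support of $F_j$ lies in
\begin{equation}\label{supp}
t_-\le t\le t_-+6\ell^2,\qquad \big||x|-r_j\big|\le C_NT^{2c-1},
\end{equation}
and at each time it has width $O(\ell)$. By (\ref{Vb}) and the identity $\mu^pT^{pn/2-2p}=T^3$, we have $|F|+|JF|\le C_NT^{3+2pc}$. Hence
\begin{equation}\label{Fb}
\|F(t)\|_1+\|JF(t)\|_1\le C_NT^{6c}\ell^{-2},\qquad \|F\|_{L^1\cH}\le C_NT^{1/2+6c}.
\end{equation}

\begin{lem}\label{lmass}
The numbers $a_{j,T}=-i\iint F_j\,dxdt$ satisfy $a_{j,T}=a_j+o(1)$.
\end{lem}
\begin{proof}
Put $s=1/(T^2t)$ and $y=x/(Tt)$, and write $|y|=r_j+X/T$, $s=s_*-\xi/T^2$. Then $\Theta_j=\chi(X/T^c)\chi(\xi/T^{2c})$. On its support, by (\ref{model}) and (\ref{Z3}),
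\begin{gather*}
V=T^{-2}b_j(X^2+i\xi)\big(1+O(\theta+\ell)\big),\\
\frac{|x|^2}{2t}=\frac{|y|^2}{2s}=\frac{Tr_j^2}2+r_jX+\frac{r_j^2\xi}2+O(T^{4c-1}),\\
t^{-pn/2}\,dxdt=|\mathbb S^{n-1}|r_j^{n-1}T^{pn/2-3}\big(1+O(T^{2c-1})\big)\,dXd\xi .
\end{gather*}
The powers of $T$ cancel against $\mu^p$, and $e^{iTr_j^2/2}=1$. The errors contribute at most $C_NT^{6c}(\theta+T^{4c-1})=o(1)$. The claim now follows from Lemma \ref{lI} and (\ref{bj}).
\end{proof}

We use the notation of Lemma \ref{lY} on $I=[t_-,t_0]$. Put
\[
h_0=\cD F-S(t-t_-)Q,\qquad
[\,g\,]=\|g\|_{W^{1,q}}+\|g\|_{W^{1,\infty}}+\|\jy^{-4}\nabla^2g\|_\infty .
\]

\begin{lem}\label{lh}
For $T$ large in terms of $N$, we have $\|h_0\|_{Y^1}\lesssim N^{-\sigma}$. Moreover, $[\,\wt h_0(t)\,]\le C(Q,t_0)N^{-\sigma}$ for all $t\ge t_0$.
\end{lem}
\begin{proof}
Lemma \ref{lsph}, (\ref{supp}) and (\ref{Fb}) give $\|h_0\|_q+\|Jh_0\|_q\le C_NT^{6c}\tau^{-\kappa}$. So the times $t\le4/T$ contribute at most $C_NT^{6c-\alpha/4}=o(1)$ to the $Y^1$ norm.

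Let $t\ge4/T$, and let $\mathsf m_j$ be the uniform probability measure on $|x|=r_j$. Write $h_0$ as the sum of the three waves
\[
\cD F-\sum_ja_{j,T}S(t)\mathsf m_j,\qquad \sum_j(a_{j,T}-a_j)S(t)\mathsf m_j,\qquad \sum_ja_jS(t)\mathsf m_j-S(t-t_-)Q .
\]
We claim that each of them, denoted by $g$, satisfies
\begin{equation}\label{two}
|\wt g|+|\nabla\wt g|\le A\jy^{-(n-1)/2},\qquad \sum_{k\le2}|\nabla^k\wt g|\le A'\jy^4(1+t^{-1})^2,
\end{equation}
where $(A,A')$ equals, respectively,
\[
(C_NT^{6c},\,C_NT^{8c-1}),\qquad (o(1),\,o(1)),\qquad (C,\,CN^{-1}).
\]
The first bound follows from Lemma \ref{lsph}, since $J$ commutes with the flow and all sources act at times $t'\le t/2$.

For the second, note that the wave from a unit point source at $(t',x')$ is, in the variable $y$,
\begin{equation}\label{kernel}
\big(2\pi i(1-t'/t)\big)^{-n/2}\exp\Big(i\,\frac{t'|y|^2-2y\cdot x'+|x'|^2/t}{2(1-t'/t)}\Big).
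\end{equation}
Let $0\le t'\le\min\{1,t/2\}$ and let $x'$ be bounded. Then the $y$-derivatives of (\ref{kernel}) of order at most two are $O(\jy^2)$. Their Lipschitz constants in $(t',x')$ are $O(\jy^4(1+t^{-1})^2)$. In the first wave, a source of total variation $C_NT^{6c}$ is moved by at most $C_NT^{2c-1}$ in $(t',x')$. In the third, a source of total variation $\|Q\|_1$ is moved by at most $N^{-1}+T^{-1}$. The second is covered by Lemma \ref{lmass}. This proves (\ref{two}).

Take the geometric mean of the two bounds, with weights $1-\sigma$ and $\sigma$. Since $8c<\sigma$, we obtain
\[
|\wt h_0|+|\nabla\wt h_0|\lesssim N^{-\sigma}(1+t^{-1})^{2\sigma}\jy^{-(n-1)/2+(n+7)\sigma/2}.
\]
The last factor belongs to $L^q\cap L^\infty$. Also $\tau^{\gamma-\kappa-2\sigma}\in L^2(0,1)$, because $2\sigma<\alpha/4$. Together with (\ref{two}), this gives both assertions.
\end{proof}

\subsection{The exact solution up to time $t_0$}

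\begin{lem}\label{lw}
There is $t_Q\in(0,1]$ with the following property. Let $t_0\le t_Q$, let $N$ and then $T$ be large, and put $\delta_N=N^{-\sigma\alpha/2}$. There is a radial free wave $h$ on $[t_0,\infty)$ such that
\begin{gather*}
\|(u-U-h-\Psi)(t_0)\|_{\cH}+\sup_{t\ge t_0}[\,\wt h(t)\,]\le C(Q,t_0)\delta_N,\\
\sup_{t\ge t_0}\|\wt h(t)\|_{H^1}\le C_NT^{1/2+6c}.
\end{gather*}
\end{lem}
\begin{proof}
By (\ref{Ueq}), the difference $w=u-U$ solves
\[
\cL w=\lambda f(w)+\lambda\Lambda(U,w)+F-\cR .
\]
We have $|s-s_*|=|t-T^{-1}|/(Tt)$. So (\ref{f2}) and (\ref{Vb}) give
\[
\|\Lambda(U,w)\|_{\cH}\le\omega(t)\|w\|_{\cH},\qquad
\omega(t)=C_NT^{\nu-\beta}t^{-\beta}\Big(1+\frac t{|t-T^{-1}|}\Big)^{1-\alpha}.
\]
This weight satisfies
\begin{equation}\label{om}
\int_{\tin}^{t_-}\omega\,dt\le C_NT^{\nu+\beta-2}\log T,\qquad \int_{t_-}^1\omega\,dt\le C_NT^{\nu-1}\log T .
\end{equation}
On $[\tin,t_-]$ we have $F=0$. The usual small data Strichartz argument, with (\ref{Ueq}), (\ref{init}) and (\ref{om}), gives $\|w(t_-)\|_{\cH}=o(1)$.

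For $t\ge t_-$ write
\begin{gather*}
w=S(t-t_-)Q+h_0+e+\lambda\cD f(w),\\
e=S(t-t_-)w(t_-)+\cD\big(\lambda\Lambda(U,w)-\cR\big).
\end{gather*}
Let $M_0\ge1$, depending only on $Q$, bound the $Y^1$ norm of $S(t-t_-)Q$ on $[t_-,1]$. Suppose that $\|w\|_{Y^1}\le4M_0$ on some interval $[t_-,t_+]\subset I$. If $t_Q$ is small, we may apply Lemma \ref{lY}(c) to $w$ and to $Jw$. With (\ref{Fb}) and (\ref{om}) this gives
\begin{equation}\label{wH}
\|w\|_{L^\infty\cH}\le C_NT^{1/2+6c}.
\end{equation}
By the Strichartz estimates and the choice of $c$,
\begin{equation}\label{err}
\|e\|_{Y^1}+\|e\|_{L^\infty\cH}\le o(1)+C_NT^{\nu-1/2+6c}\log T=o(1).
\end{equation}
Lemmas \ref{lY} and \ref{lh} now yield $\|w\|_{Y^1}\le2M_0+Ct_0^{\alpha/4}(4M_0)^p$. This is at most $3M_0$ if $t_Q$ is small in terms of $M_0$. By continuity in $t_+$, these bounds hold on all of $I$. The same argument gives $\|\psi\|_{Y^1}\le3M_0$ for $\psi(t)=\Psi(t-t_-)$.

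Let $g=\lambda(f(w)-f(\psi))$, so that
\[
w-\psi=h_0+e+\cD g .
\]
Apply (\ref{f1}) and Lemma \ref{lY}, decreasing $t_Q$ if necessary. We first get $\|w-\psi\|_Y\lesssim N^{-\sigma}$. Then we get
\[
\|J(w-\psi)\|_Y\lesssim N^{-\sigma}+\|w-\psi\|_Y^{\alpha/2}\lesssim\delta_N .
\]
Consequently $\|g\|_{Y'}+\|Jg\|_{Y'}\lesssim\delta_N$.

Set
\[
g_1=\mathbf 1_{\{t\le t_0/2\}}\chi(|x|)g,\qquad h=h_0+\cD g_1 .
\]
Then $h$ is a free wave for $t\ge t_0/2$. By Lemma \ref{lY}(b), $g_1$ and $Jg_1$ are $O(\delta_N)$ in $L^1_t(L^1\cap L^{q'})$. The dispersive estimates and (\ref{kernel}) give $[\,\wt{\cD g_1}(t)\,]\le C(Q,t_0)\delta_N$ for $t\ge t_0$. With Lemma \ref{lh}, this bounds $[\,\wt h\,]$.

The rest of $g$ consists of two parts. The part $(1-\chi(|x|))g$ is $O(\delta_N)$ in $L^1L^2$. The part $\mathbf 1_{\{t>t_0/2\}}\chi(|x|)g$ is at most $C(Q,t_0)\delta_N$ in $L^{2/p}L^{q'}$. This space embeds in a dual Strichartz space, because $p/2\le1-\kappa/2$. The same bounds hold after applying $J$. Therefore
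\[
\|(w-\psi-h)(t_0)\|_{\cH}\le C(Q,t_0)\delta_N .
\]
Also $\psi(t_0)\to\Psi(t_0)$ in $\Sigma$ as $T\to\infty$. Finally, $\|h(t)\|_{\cH}$ is constant for $t\ge t_0$, and (\ref{wH}) bounds it at $t_0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P}}]
Constants may now depend on $Q$, $t_0$ and $K$. Put
\[
\zeta(y)=1-\chi(|y|/K),\qquad B=\wt U+\wt h,\qquad z=\wt u-\zeta B .
\]
For $t\ge t_0$ we have $|s-s_*|\ge1/(2T)$. So (\ref{Vb}) gives
\[
\|\wt U\|_{W^{2,\infty}}\le C_N\mu=o(1),\qquad |\nabla\wt U|\le C_N|\wt U|,\qquad \|\wt U\|_{H^1}\le C_NT^{2+3/p}.
\]
With Lemma \ref{lw}, this proves (b) once $N$ and then $T$ are large. The equation in (c) holds with
\[
G=\lambda t^{-\beta}\big(f(z+\zeta B)-f(z)-\zeta f(\wt U)\big)-\frac1{2t^2}[\Delta,\zeta]B-\zeta\wt\cR .
\]
Clearly $G=0$ for $|y|\le K$. On $K\le|y|\le2K$ the function $B$ is $O(\delta_N)$ in $C^2$. There (\ref{f1}) gives
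\[
|G+\zeta\wt\cR|\lesssim\delta_Nt^{-1}(1+|z|),\qquad |\nabla(G+\zeta\wt\cR)|\lesssim\delta_N^\alpha t^{-1}(1+|z|+|\nabla z|).
\]

On $|y|\ge2K$ the expression in parentheses in $G$ equals
\[
\Lambda(\wt U,z+\wt h)+\big(f(z+\wt h)-f(z)\big).
\]
By (\ref{f2}), the first term is bounded by $C_N\mu^\alpha(|z|+|\wt h|)$, and its gradient by $C_N\mu^\alpha(|z|+|\nabla z|+|\wt h|+|\nabla\wt h|)$. These bounds are acceptable, since
\[
\mu^\alpha\|\wt h\|_{H^1}\le C_NT^{\nu-1/2+6c}=o(1).
\]
For the second term, (\ref{f1}) and H\"older's inequality give, for $k=0,1$,
\[
\|\nabla^k(f(z+\wt h)-f(z))\|_{L^2(|y|>2K)}\lesssim\|z\|_2^\alpha\|\wt h\|_{W^{1,\frac2{1-\alpha}}}+\|\wt h\|_{W^{1,2p}}^p+k\|\wt h\|_\infty^\alpha\|\nabla z\|_{L^2(|y|>K)}.
\]
All these norms of $\wt h$ are $O(\delta_N)$, because $q\le2p\le2/(1-\alpha)$. Together with (\ref{Ueq}), this gives (c) with $C\delta_N^\alpha+o(1)$ in place of $\delta$. It remains to take $N$ and then $T$ large.
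\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
By continuous dependence in $L^2$ and a diagonal argument, we may assume that $Q=\Psi(0)$ is as in Proposition \ref{P}. Given $M$, apply the proposition with $t_0\le1/M$ and $K=M/t_0$.

By (c) and $\operatorname{Im}\lambda\le0$, the norm $\|z\|_2$ is bounded on $[t_0,M+1]$, and $\|G\|_{L^1L^2}=O(\delta)$ there. Return to the variable $x$ and use $L^2$ stability. We find that $\|z-\wt\Psi\|_{L^\infty([t_0,M+1];L^2)}\to0$ as $\delta\to0$. Now $z=\wt u$ for $|y|\le K$, and $\tin\le\delta$. Letting $M,k_0\to\infty$, and $\delta\to0$ fast enough, gives (\ref{univ}).

For the last assertion, choose $\Psi(1)$ radial, unbounded on the unit ball, and so small in $L^2$ that the solution exists on $[0,1]$. Then (\ref{univ}) forces $T_j^{2/\alpha}\|u_j(T_j^2)\|_\infty\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s4}

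In this section $\lambda=-1$, and
\[
P(g)=\frac2{\alpha+2}\int|g|^{\alpha+2},\qquad E(g)=\frac12\|\nabla g\|_2^2-P(g).
\]
We first bound the energy and the mass inside a cone for all times. We then apply the variational characterization of $R$.

\subsection{An almost monotone energy}

For $a\in\{0,1\}$ choose a radial $\varphi_a\in C_0^\infty$ such that
\[
\varphi_a\ge0,\qquad \nabla^2\varphi_a\le\mathrm{Id},\qquad \varphi_a(y)=a+\tfrac12|y|^2\quad\text{for }|y|\le1 .
\]
To obtain one, let the radial profile level off at a constant and then decrease slowly to zero, keeping its second derivative at most $1$.

For $L\ge12$ put $\phi_a(y)=L^2\varphi_a(y/L)$. Let $K=K(L)$ be such that both $\phi_0$ and $\phi_1$ are supported in $|y|\le K$. Taylor's formula gives
\[
0\le\phi_a(y-\nabla\phi_a(y))\le\phi_a(y)-\tfrac12|\nabla\phi_a(y)|^2 .
\]
Define
\begin{align}
\cE_a(t,z)&=\int\Big(\frac{|\nabla z|^2}{2t^2}+\frac1t\nabla\phi_a\cdot\operatorname{Im}(\bar z\nabla z)+\phi_a|z|^2\Big)dy-t^{-\beta}P(z)\label{E1}\\
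&=\int\Big(\frac12\Big|\frac{\nabla z}t+iz\nabla\phi_a\Big|^2+\Big(\phi_a-\frac12|\nabla\phi_a|^2\Big)|z|^2\Big)dy-t^{-\beta}P(z).\label{E2}
\end{align}
Let $z^\flat(t,x)$ be the function with $\wt{z^\flat}=\chi_Lz$, where $\chi_L(y)=\chi(2|y|/L)$.

\begin{lem}\label{lmon}
For $t_0\in(0,1]$ there is $C_*$, independent of $L$, with the following property. Let $z$ be radial and continuous in $H^1$ on an interval with left endpoint $t'\ge t_0$. Suppose that it satisfies Proposition \ref{P}(c) with $\delta\le1/L$. Put
\[
\eta=C_*(Lt')^{-1/2}(1+\|z(t')\|_2)^3 .
\]
If $\cE_0(t',z(t'))+\eta<0$, then on the whole interval, for $a=0,1$,
\begin{gather}
\cE_a(t,z(t))\le\cE_a(t',z(t'))+\eta,\label{m1}\\
E(z^\flat(t))+aL^2\|z^\flat(t)\|_2^2\le\cE_a(t,z(t))+\eta.\label{m2}
\end{gather}
\end{lem}
\begin{proof}
Let $\rho(t)=1+\|z(t)\|_2$. Then $\rho'\le\|G\|_2\le\delta\rho/t$, so
\begin{equation}\label{rho}
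\rho(t)\le\rho(t')(t/t')^{1/12}.
\end{equation}
We work on an initial interval on which $\cE_0\le0$. Put $k=\|\nabla z\|_2/t$. By (\ref{E1}) and the Gagliardo--Nirenberg inequality, $k^2\lesssim L\rho k+\rho^{2+\alpha-\beta}k^\beta$. Since $\alpha\le2-\beta$, this gives
\begin{equation}\label{kb}
k\lesssim L\rho^2 .
\end{equation}
We next use the radial inequality $|z(y)|^2\lesssim|y|^{1-n}\|z\|_2\|\nabla z\|_2$. It yields
\begin{equation}\label{out}
t^{-\beta}\|z\|^\alpha_{L^\infty(|y|\ge L/2)}\lesssim L^{\alpha-\beta}t^{\alpha/2-\beta}\rho^{3\alpha/2}\lesssim(Lt)^{-1/2}\rho .
\end{equation}

The energy identity and the local laws for mass and momentum give
\begin{align*}
\frac{d\cE_a}{dt}={}&-\frac1{t^3}\int(\mathrm{Id}-\nabla^2\phi_a)(\nabla z,\nabla\bar z)
+\frac{\alpha}{\alpha+2}\,\frac1{t^{1+\beta}}\int(n-\Delta\phi_a)|z|^{\alpha+2}\\
&-\frac1{4t^3}\int|z|^2\Delta^2\phi_a
+\frac1{t^2}\operatorname{Im}\int\nabla\bar z\cdot\nabla G-\frac2{t^\beta}\operatorname{Im}\int\overline{f(z)}\,G .
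\end{align*}
Here we used that $G=0$ on the support of $\phi_a$. Since $G\in L^1_{\rm loc}H^1$, the identity is justified by the usual regularization.

Let $D=\|\nabla z\|_{L^2(|y|>K)}$. The first term is at most $-t^{-3}D^2$. The fourth is at most $t^{-3}(2\delta D^2+\delta\rho^2)$, and the third is $O(L^{-2}t^{-3}\rho^2)$. The integrands of the second and fifth terms vanish for $|y|\le L$, so (\ref{out}) applies to them. Altogether,
\[
\frac{d\cE_a}{dt}\le CL^{-1/2}t^{-3/2}\rho^3 .
\]
By (\ref{rho}) this integrates to (\ref{m1}). In particular $\cE_0$ stays below a negative constant, so all these bounds hold on the whole interval.

For (\ref{m2}), note that the integrand in (\ref{E2}) is nonnegative. On $|y|\le L$ it equals $\frac12|t^{-1}\nabla z+iyz|^2+aL^2|z|^2$. On the other hand,
\[
\|\nabla z^\flat\|_2^2=\int\chi_L^2\,|t^{-1}\nabla z+iyz|^2-t^{-2}\int|z|^2\chi_L\Delta\chi_L .
\]
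By (\ref{out}) we also have $P(z^\flat)\ge t^{-\beta}P(z)-C(Lt)^{-1/2}\rho^3$. These facts and (\ref{rho}) give (\ref{m2}).
\end{proof}

\subsection{Persistence of the soliton}

We use the following consequence of the compactness of minimizing sequences \cite{CL} and the uniqueness of $R$ \cite{Kw}. One has $E(R)<0$. If $g_j\in H^1$ are radial, with
\[
\limsup\|g_j\|_2\le\|R\|_2,\qquad \limsup E(g_j)\le E(R),
\]
then $\inf_\vartheta\|g_j-e^{i\vartheta}R\|_{H^1}\to0$. (The masses converge, because the minimal energy is strictly decreasing in the mass.)

Fix $k_0$ and $0<\eta_0<\min\{1,|E(R)|\}/10$. Choose a radial $Q\in C_0^\infty(\R^n\setminus\{0\})$ with
\[
E(Q)<E(R)+\eta_0,\qquad \|Q\|_2^2<\|R\|_2^2+\eta_0,
\]
and take $t_0=t_Q$. Since $\Psi(t_0)\in\Sigma$, dominated convergence and the conservation laws give
\[
\cE_0(t_0,\wt\Psi(t_0))\to E(Q),\qquad L^{-2}\cE_1(t_0,\wt\Psi(t_0))\to\|Q\|_2^2\qquad(L\to\infty).
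\]
Take $L$ large. Then apply Proposition \ref{P} with $K=K(L)$ and with $\delta\le1/L$ small. We can arrange that $\|z(t_0)\|_2^2<\|R\|_2^2+\eta_0$, that
\[
\cE_0(t_0,z(t_0))<E(R)+\eta_0,\qquad L^{-2}\cE_1(t_0,z(t_0))<\|R\|_2^2+\eta_0,
\]
and that Lemma \ref{lmon} applies to $z$ on $[t_0,t_1]$, $t_1=T^{40}$, with $\eta\le\eta_0$.

At time $t_1$ we pass from $z$ to $\wt u$. The two functions agree on the support of $\phi_a$, and they differ by at most $T^5$ in $H^1$. By (\ref{rho}), (\ref{kb}) and (\ref{out}),
\[
\cE_a(t_1,\wt u(t_1))-\cE_a(t_1,z(t_1))\le C\big(Lt_1^{-5/6}T^5+t_1^{-2}T^{10}+t_1^{-1/4}\big).
\]
This is at most $\eta_0$ for large $T$. Moreover $\|\wt u(t_1)\|_2\lesssim T^5$. So Lemma \ref{lmon} applies to $\wt u$ on $[t_1,\infty)$, with $G=0$ and $\eta=O(T^{-5})\le\eta_0$.

Put $u^\flat(t,x)=\chi(2|x|/(Lt))u(t,x)$. It coincides with $z^\flat$ for $t\le t_1$. We have shown that, for all $t\ge t_0$,
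\[
E(u^\flat(t))\le E(R)+5\eta_0,\qquad \|u^\flat(t)\|_2^2+L^{-2}E(u^\flat(t))\le\|R\|_2^2+5\eta_0 .
\]
By the Gagliardo--Nirenberg inequality, $E(g)\ge-C_R$ whenever $\|g\|_2^2\le\|R\|_2^2+1$. We may assume that $L$ was chosen with $C_RL^{-2}<\eta_0$. Continuity in $t$ then gives
\[
\|u^\flat(t)\|_2^2\le\|R\|_2^2+6\eta_0\qquad\text{for all }t\ge t_0 .
\]
By the variational statement above,
\[
\sup_{t\ge t_0}\inf_\vartheta\|u^\flat(t)-e^{i\vartheta}R\|_{H^1}\to0\qquad\text{as }\eta_0\to0 .
\]

Finally, $u^\flat=u$ for $|x|\le Lt/2$, and the solution $v$ with datum $u_0$ satisfies $v^T(t)=u(t+\tin)$. Taking $\eta_0\to0$, $k_0\to\infty$ and $\delta\to0$ proves (\ref{soliton}).

The lower bound on the local mass follows by rescaling. Free waves, and functions of the form $t^{-n/2}e^{i\Phi}W(x/t)$, tend to zero in $L^2$ of every fixed ball. This gives the remaining assertions of Theorem \ref{T2}. \qed

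\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[\textbf{Proof of Lemma \ref{lI}}]
For $\operatorname{Re}(A+B)>-3/2$ let
\[
H_{A,B}(X,\xi)=(X^2+i\xi)^A(X^2-i\xi)^B,
\]
with principal branches. This function is locally integrable and smooth away from the origin. It is homogeneous under $(X,\xi)\mapsto(\rho X,\rho^2\xi)$, and $f(X^2+i\xi)=H_{1+\alpha/2,\,\alpha/2}$. For $r\in\R$ and $\omega>0$ put
\[
I_\rho=\iint e^{i(rX+\omega\xi)}\chi(X/\rho)\chi(\xi/\rho^2)H_{A,B}\,dXd\xi .
\]
If $\rho\le\rho'\le2\rho$, the difference of the two cutoffs is, after rescaling, supported in a fixed compact set that avoids the origin. Integration by parts in $\xi$ gives $I_{\rho'}-I_\rho=O(\rho^{-j})$ for every $j$, locally uniformly in the parameters. Hence $I_\infty=\lim I_\rho$ exists, is holomorphic in $(A,B)$, and is continuous in $(r,\omega)$. On $\{\omega>0\}$ it coincides with the distributional Fourier transform of $H_{A,B}$.

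Let first $A,B\in(-3/4,-1/2)$. For $X\ne0$ we have
\[
(X^2\pm i\xi)^A=\frac1{\Gamma(-A)}\int_0^\infty b^{-A-1}e^{-b(X^2\pm i\xi)}db,
\]
and both factors of $H_{A,B}$ belong to $L^2_\xi$. The convolution theorem gives
\[
\int e^{i\omega\xi}H_{A,B}\,d\xi=\frac{2\pi}{\Gamma(-A)\Gamma(-B)}\int_0^\infty b^{-B-1}(b+\omega)^{-A-1}e^{-(2b+\omega)X^2}db .
\]
The right side is integrable in $X$. Take its Fourier transform in $X$ and set $\omega=r^2/2$. We get
\[
I_\infty=\frac{2\pi^{3/2}}{\Gamma(-A)\Gamma(-B)}\int_0^\infty b^{-B-1}g(b)\,db,\qquad
g(b)=\frac{e^{-\omega/(4b+2\omega)}}{(b+\omega)^{A+1}(2b+\omega)^{1/2}} .
\]
One integration by parts yields
\begin{equation}\label{Iform}
I_\infty=-\frac{2\pi^{3/2}}{\Gamma(-A)\Gamma(1-B)}\int_0^\infty b^{-B}g'(b)\,db .
\end{equation}
Both sides of (\ref{Iform}) are holomorphic on the convex set where $\operatorname{Re}B<1$ and $\operatorname{Re}(A+B)>-3/2$. So (\ref{Iform}) holds at $A=1+\alpha/2$, $B=\alpha/2$. There $\Gamma(-A)>0$ and $\Gamma(1-B)>0$, while
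\[
\frac{g'(b)}{g(b)}=-\frac{A+1}{b+\omega}-\frac1{2b+\omega}+\frac{\omega}{(2b+\omega)^2}<0 .
\]
Therefore $\mathcal I(r)=I_\infty>0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BFGV} J. Bellazzini, L. Forcella, V. Georgiev, N. Visciglia, Pseudoconformal characterizations of scattering in weighted Sobolev spaces for non-scaling-invariant mass-subcritical NLS, arXiv:2611.14390.
\bibitem{Caz} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CDW} T. Cazenave, F. Dickstein, F. B. Weissler, Non-regularity in H\"older and Sobolev spaces of solutions to the semilinear heat and Schr\"odinger equations, Nagoya Math. J. 226 (2017).
\bibitem{CL} T. Cazenave, P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982).
\bibitem{CN1} T. Cazenave, I. Naumkin, Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation, Commun. Contemp. Math. 19 (2017); arXiv:1603.03204.
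\bibitem{CN2} T. Cazenave, I. Naumkin, Modified scattering for the critical nonlinear Schr\"odinger equation, J. Funct. Anal. 274 (2018).
\bibitem{CW} T. Cazenave, F. B. Weissler, Rapidly decaying solutions of the nonlinear Schr\"odinger equation, Comm. Math. Phys. 147 (1992).
\bibitem{CW2} T. Cazenave, F. B. Weissler, Asymptotically self-similar global solutions of the nonlinear Schr\"odinger and heat equations, Math. Z. 228 (1998).
\bibitem{GOV} J. Ginibre, T. Ozawa, G. Velo, On the existence of the wave operators for a class of nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994).
\bibitem{Gr} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).
\bibitem{HLN} N. Hayashi, C. Li, P. I. Naumkin, Critical nonlinear Schr\"odinger equations in higher space dimensions, J. Math. Soc. Japan 70 (2018).
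\bibitem{HN} N. Hayashi, P. I. Naumkin, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations, Amer. J. Math. 120 (1998).
\bibitem{IT} M. Ifrim, D. Tataru, Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension, Nonlinearity 28 (2015).
\bibitem{KP} J. Kato, F. Pusateri, A new proof of long-range scattering for critical nonlinear Schr\"odinger equations, Differential Integral Equations 24 (2011).
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{LS} H. Lindblad, A. Soffer, Scattering and small data completeness for the critical nonlinear Schr\"odinger equation, Nonlinearity 19 (2006).
\bibitem{LZ} X. Liu, T. Zhang, Global existence and asymptotics for the modified two-dimensional Schr\"odinger equation in the critical regime, Nonlinearity 36 (2023).
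\bibitem{MMT} Y. Martel, F. Merle, T.-P. Tsai, Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations, Duke Math. J. 133 (2006).
\bibitem{NO} K. Nakanishi, T. Ozawa, Remarks on scattering for nonlinear Schr\"odinger equations, NoDEA 9 (2002).
\bibitem{SW} J. Shen, Y. Wu, Modified wave operators for the critical long-range nonlinear Schr\"odinger equation, arXiv:2611.31754.
\bibitem{Sh} A. Shimomura, Asymptotic behavior of solutions for Schr\"odinger equations with dissipative nonlinearities, Comm. Partial Differential Equations 31 (2006).
\end{thebibliography}

\end{document}
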